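\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Riesz}{\mathsf{Riesz}}

\begin{document}

\title{\Large\bf Riesz gases on the line, DLR equations and universality of local statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{120mm}
\begin{center}{\bf Abstract}\end{center}
By combining potential theory with optimal transportation, we determine the local statistics of the one-dimensional Riesz gas with interaction $|x|^{-s}$, $0<s<1$, at every positive temperature. The confining potential $V$ need only be locally H\"older continuous with an exponent larger than $1-s$. It may be non-convex, and the equilibrium measure may have any number of cuts. We first prove a local law on the microscopic scale. We then show that the canonical DLR equations have exactly one tempered solution of density one, without assuming translation invariance. This yields bulk universality at fixed energy: at every bulk point, with no averaging, the rescaled particles converge to a point process that depends on $V$ only through the local density. The uniqueness proof applies to blocks of consecutive particles the monotonicity inequality that Li, Li and Xie used for the mean-field limit of Dyson's Brownian motion. We close with examples and two conjectures.
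\end{minipage}
\end{center}

\noindent{\bf Key words and phrases:}\ \ Riesz gas, bulk universality, DLR equations, local law, displacement convexity, Wasserstein distance.

\section{Introduction}

\subsection{Background}

Fix $0<s<1$ and $\beta>0$, and write $g(x)=|x|^{-s}$. Throughout, $V:\R\to\R$ satisfies
\begin{equation}\label{V}
V\in C^{0,a}_{\rm loc}(\R)\ \text{ for some } a\in(1-s,1],\qquad \liminf_{|x|\to\infty}\frac{V(x)}{\log|x|}>0 .
\end{equation}
For large $N$, the Riesz gas with potential $V$ is the probability measure
\[
P_N(dx)=\frac1{Z_N}\exp\Big(-\beta N^{-s}\Big[\sum_{i<j}g(x_i-x_j)+N\sum_{i=1}^NV(x_i)\Big]\Big)\,dx_1\cdots dx_N .
\]
The factor $N^{-s}$ makes the interaction between neighbouring particles of order one. See \cite{Lew,Ser} for surveys.

By Frostman's theorem (see \cite[Chapter 2]{Ser}), the functional
\[
\mu\mapsto\frac12\iint g(x-y)\,d\mu(x)d\mu(y)+\int V\,d\mu
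\]
has a unique minimizer $\mu_V$ among probability measures. Its support is compact, and there is a constant $c_V$ such that
\begin{equation}\label{EL}
\zeta:=g*\mu_V+V-c_V\geq0\ \ \text{Lebesgue-a.e.},\qquad \zeta=0\ \ \mu_V\text{-a.e.}
\end{equation}
By Lemma \ref{eq} below, $\mu_V$ has a bounded density $\rho_V$, which is continuous in the interior of the support. A {\it bulk point} is an interior point $x_*$ of the support with $\rho:=\rho_V(x_*)>0$. The local statistics at $x_*$ are those of
\begin{equation}\label{blow}
\omega_N=\sum_{i=1}^N\delta_{y_i},\qquad y_i=N\rho\,(x_i-x_*).
\end{equation}
In these coordinates the equilibrium density is $\mu_N(y)=\rho^{-1}\rho_V(x_*+y/(N\rho))$.

If $g$ is replaced by $-\log|x|$ and $s$ by $0$, then $P_N$ is a $\beta$-ensemble of random matrix theory. For the Gaussian potential, Valk\'o and Vir\'ag \cite{VV} showed that $\omega_N$ converges to the process ${\rm Sine}_\beta$. Bourgade, Erd\H os and Yau \cite{BEY}, Shcherbina \cite{Shc}, and Bekerman, Figalli and Guionnet \cite{BFG} showed that the same local statistics appear for large classes of regular potentials. This property is called bulk universality.

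\subsection{Motivation}

The works just cited compare a general ensemble with the Gaussian one, which has a tridiagonal matrix model. No solvable reference model is known for $0<s<1$, and the theory is less complete.

On the circle, with no external potential, Boursier \cite{Bou1,Bou2} proved optimal rigidity and convergence to a limiting point process. Dereudre and Vasseur \cite{DV} proved DLR equations for limits of the periodic gas. For confined gases, Lebl\'e and Serfaty \cite{LS} proved a large deviation principle for the local configuration averaged over the position of the origin. Peilen and Serfaty \cite{PS} proved local laws and fluctuation bounds under regularity assumptions. The rate function of \cite{LS} is a free energy of stationary processes. Its minimizer is unique, as shown by Erbar, Huesmann and Lebl\'e \cite{EHL} for the log-gas and by Huesmann and M\"uller \cite{HM} for Riesz interactions.

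These results identify averaged local statistics. They leave open the universality problem at fixed energy:
\begin{quote}
{\it Does $\omega_N$ converge at each bulk point, and is the limit independent of $V$ apart from the local density?}
\end{quote}
To our knowledge, convergence at a fixed point was not known for any potential, even $V(x)=x^2/2$. We answer both questions positively under (\ref{V}).

\subsection{Infinite particle systems}

We identify a configuration $\omega$ with its counting measure and use the vague topology. Put $\jp x=2+|x|$, and let $J_x$ be the closed interval with endpoints $0$ and $x$.

Let $b>0$. A point process on $\R$ is a {\it Gibbs state} at inverse temperature $b$ if $\sum_{y\in\omega}\jp y^{-1-s}<\infty$ almost surely and the following canonical Dobrushin--Lanford--Ruelle (DLR) equations hold. Let $J$ be any bounded open interval, with midpoint $x_J$. Given $\omega|_{J^c}$ and $n=\omega(J)$, the points in $J$, listed in random order, have density proportional to $e^{-bH_J}$ on $J^n$, where
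\begin{equation}\label{DLR}
H_J=\sum_{i<j}g(x_i-x_j)+\sum_{i=1}^n\ \sum_{y\in\omega\setminus J}\big(g(x_i-y)-g(x_J-y)\big).
\end{equation}
A Gibbs state is simple and has no fixed atoms. We call it {\it tempered} if, for some $\theta<(1+s)/2$,
\begin{equation}\label{temp}
\E\Big[\sup_{x\in\R}\Big(\frac{\big|\omega(J_x)-|x|\big|}{\jp x^{\theta}}\Big)^p\Big]<\infty\qquad\text{for all } p<\infty .
\end{equation}
Thus a tempered state has density one. It is not assumed to be stationary.

For the log-gas, the DLR equations are due to Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM}. Assiotis \cite{Ass} recently proved a uniqueness theorem for them, and Chabredier and Lebl\'e \cite{CL} proved the corresponding variational principle. Together with \cite{EHL,HM}, these are the closest antecedents of Theorem \ref{uniq} below. For $-1<s<0$ the particles stay close to a lattice; see Pei \cite{Pei}.

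\subsection{Displacement convexity and the monotonicity of the gradient}

Our starting point is an idea of Li, Li and Xie \cite{LLX}, who build on the calculus of Otto and of Carrillo, McCann and Villani \cite{CMV}. The logarithmic repulsion is not Lipschitz, but it is convex on each side of its singularity, and optimal transport on the line preserves order. Adding the tangent inequalities at the two ends of a Wasserstein geodesic then shows that the gradient of the energy is monotone. In \cite{LLX} this gives contraction and uniqueness for the McKean--Vlasov equation of the generalized Dyson Brownian motion, which describes the macroscopic density.

We use the same mechanism on the microscopic scale, for the law of $K$ consecutive gaps. The entropy must now be included. Its gradient is monotone by McCann's displacement convexity \cite{McC}, in the following form.

\begin{theorem}\label{mono}
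{\rm (See \cite[Section 10.1.1 and Theorem 10.4.6]{AGS}.)} Let $\nu,\nu'\in W^{1,1}(\R^K)$ be probability densities with finite second moments. Suppose that $\nabla\nu=\sigma\nu$ and $\nabla\nu'=\sigma'\nu'$, with $\sigma\in L^2(\nu)$ and $\sigma'\in L^2(\nu')$. If $(X,X')$ is their optimal coupling for the quadratic cost, then
\[
\E\big[(\sigma(X)-\sigma'(X'))\cdot(X-X')\big]\geq0 .
\]
\end{theorem}

For two Gibbs states, the forces inside a block contribute to this expectation a negative term of order $K$, unless the states agree. The forces from outside the block contribute $O(K^{2\theta-s})$. This explains the threshold $(1+s)/2$ in (\ref{temp}).

\subsection{Main results}

Our first result is a local law that requires no regularity beyond (\ref{V}).

\begin{theorem}\label{local}
Let $x_*$ be a bulk point and let $s<\theta<1$. There are constants $C,\varepsilon,\delta>0$ such that, for all large $N$, there is a random variable $W\geq1$ with $\E e^{W}\leq C$ and, almost surely,
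\begin{align}
\omega_N([k,k+1))&\leq CW\log\jp k &&\text{for all integers } |k|\leq\varepsilon N,\label{L1}\\
|\omega_N(J_x)-\mu_N(J_x)|&\leq CW^2\jp x^{\theta}&&\text{for all } |x|\leq N^\delta .\label{L2}
\end{align}
\end{theorem}

The second result constructs and characterizes the limiting process.

\begin{theorem}\label{uniq}
For every $0<s<1$ and $b>0$ there is exactly one tempered Gibbs state at inverse temperature $b$. We denote it by $\Riesz_{s,b}$. It is stationary and has a trivial tail $\sigma$-field.
\end{theorem}

The third result is bulk universality at fixed energy.

\begin{theorem}\label{main}
Let $0<s<1$ and $\beta>0$, and let $V$ satisfy (\ref{V}).\\
(i) At every bulk point $x_*$, the process $\omega_N$ converges in law to $\Riesz_{s,b}$ as $N\to\infty$, where $b=\beta\rho_V(x_*)^s$.\\
(ii) For every $k\geq1$ and $f\in C_c(\R^k)$, the expectation of $\sum f(y_{i_1},\dots,y_{i_k})$, summed over distinct indices, converges to the corresponding expectation under $\Riesz_{s,b}$.\\
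(iii) The processes at finitely many distinct bulk points are asymptotically independent.
\end{theorem}

\subsection{Remarks}

\begin{remark}
The limit of the circular gas satisfies (\ref{DLR}) by \cite{DV}, and the rigidity estimates of \cite{Bou1} give (\ref{temp}) for every $\theta>s/2$. Hence $\Riesz_{s,b}$ is the process constructed in \cite{Bou2}, up to the normalization of the temperature. Our proofs do not use this identification. We do not claim that the exponent in (\ref{L2}) is optimal, and we obtain no rate in Theorem \ref{main}.
\end{remark}

\begin{remark}
Several other ideas are borrowed. Controlling a configuration through a maximum principle for its potential goes back to Dahlberg's work on Fekete points \cite{Dah}. Mean-value arguments of this kind were developed at positive temperature by Thoma \cite{Tho}. Our proof of stationarity is an infinitesimal version of the argument of Fr\"ohlich and Pfister \cite{FP}. The comparison of a volume term with a boundary term is modelled on the uniqueness theorem of Funaki and Spohn \cite{FS} for gradient fields.
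\end{remark}

Section 2 proves Theorem \ref{local}. Section 3 shows that all limits of $\omega_N$ are tempered Gibbs states, and Section 4 shows that there is at most one such state. Theorems \ref{uniq} and \ref{main} follow in Section 5. Section 6 contains examples and conjectures.

\section{The local law}

The constants $c,C>0$ may change from line to line. They never depend on $N$ or on the configuration.

\subsection{Riesz kernels and the equilibrium measure}

Let
\[
\Lambda f(x)=c_s\int\frac{f(x)-f(y)}{|x-y|^{2-s}}\,dy
\]
be the multiple of $(-\Delta)^{(1-s)/2}$ for which $\Lambda(g*f)=f=g*\Lambda f$ when $f\in C_c^\infty$. For $r>0$ put
\[
g_r(x)=(r^2+x^2)^{-s/2},\qquad p_r(x)=c_s'\,r^{1-s}(r^2+x^2)^{s/2-1},
\]
where $c_s'$ makes $p_r$ a probability density. Then $g*p_r=g_r$. This is the Euler--Lagrange equation of the Hardy--Littlewood--Sobolev optimizers \cite{Lieb}, with the constant fixed by the behaviour at infinity. Moreover,
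\begin{equation}\label{gr}
g-g_r\geq0,\qquad g-g_r\geq cr^{-s}\ \text{ on }[-r,r],\qquad \int(g-g_r)=Cr^{1-s}.
\end{equation}
The formula $g_r(x)=\Gamma(s/2)^{-1}\int_0^\infty t^{s/2-1}e^{-t(r^2+x^2)}dt$ shows that $g_r$ and $g_1-g_r$ are positive definite for $r\geq1$.

\begin{lemma}\label{eq}
The measure $\mu_V$ has a bounded density, which is continuous in the interior of its support. Moreover, $\zeta\geq0$ everywhere and $\zeta=0$ on the support.
\end{lemma}
{\it Proof}. Let $U=g*\mu_V$ and $\phi=(c_V-V)_+$. The function $\phi$ is $a$-H\"older with compact support. By (\ref{EL}), $U\geq\phi$ Lebesgue-a.e.\ and $U=\phi$ $\mu_V$-a.e. At a point $x$ where $U(x)=\phi(x)$, (\ref{gr}) gives
\[
cr^{-s}\mu_V([x-r,x+r])\leq U(x)-U*p_r(x)\leq\int(\phi(x)-\phi(x-z))p_r(z)\,dz\leq Cr^{1-s}.
\]
The last step uses $p_r(z)\leq Cr^{1-s}|z|^{s-2}$ and $a>1-s$. Hence $\mu_V$ has a bounded density. It follows that $U$ is bounded and continuous, which gives the claims about $\zeta$. In the interior of the support, $U=c_V-V$ is locally $a$-H\"older. There $\rho_V=\Lambda U$, and this function is continuous by dominated convergence. \hfill$\square$

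\subsection{Proof of Theorem \ref{local}}

Write $\omega=\omega_N$, $\mu=\mu_N$ and $b=\beta\rho^s$. The density $\mu$ has mass $N$ and is bounded uniformly in $N$. Put
\[
V_N(y)=\rho^{-s}N^{1-s}V\big(x_*+y/(N\rho)\big),
\]
and define $\zeta_N$ from $\zeta$ in the same way. The points $y_i$ have joint density proportional to
\begin{equation}\label{micro}
\exp\Big(-b\sum_{i<j}g(y_i-y_j)-b\sum_iV_N(y_i)\Big),
\end{equation}
and $V_N=\zeta_N-g*\mu+{\rm const}$. Since $\zeta\geq(V-c_V)_+$, condition (\ref{V}) gives $\int e^{-b\zeta_N}\leq CN$.

Choose $\varepsilon>0$ so that, with $R=\varepsilon N$, we have $\mu\geq1/2$ on $[-8R,8R]$. In particular $\zeta_N=0$ there. Let $I_k=[k,k+1)$ and $n_k=\omega(I_k)$.

\medskip
\textbf{(1)} {\it The potential and the energy.} Define
\[
h=g*(\omega-\mu),\qquad h^{(j)}=h-g(\cdot-y_j),\qquad \bar h=\frac1N\int h\,d\mu,
\]
\[
v=h-\bar h,\qquad v_j=h^{(j)}(y_j)-\bar h,\qquad
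\mathcal E_r=\iint g_r(x-y)\,d(\omega-\mu)(x)\,d(\omega-\mu)(y).
\]
The sum $\sum_jv_j$ equals the last double integral with $g$ in place of $g_r$ and with the diagonal removed. Expand $\sum_jv_j-\mathcal E_1$. The only negative terms are $-Ng_1(0)$ and $-2\int(g-g_1)*\mu\,d\omega$, and both are at least $-CN$. Hence
\begin{equation}\label{energy}
0\leq\mathcal E_r\leq\mathcal E_1\leq\sum_jv_j+CN,\qquad r\geq1 .
\end{equation}

\textbf{(2)} {\it Resampling one particle.} Given the other points, $y_j$ has density $z_j^{-1}e^{-bh^{(j)}-b\zeta_N}$, where $z_j$ is a normalizing constant. Thus, if $F\geq0$ and if $G_j\geq0$ depends only on the other points,
\begin{equation}\label{resample}
\E\big[G_jF(y_j)e^{bh^{(j)}(y_j)}\big]=\E\big[G_j/z_j\big]\int Fe^{-b\zeta_N}.
\end{equation}

First take $G_j=\exp(-bN^{-1}\int h^{(j)}d\mu)$, which is at least $e^{-b\bar h}$. Since $\mu$ is bounded and $\zeta_N=0$ on its support, Jensen's inequality gives $z_j\geq c\int e^{-bh^{(j)}}d\mu\geq cNG_j$. Summing (\ref{resample}) over $j$, we obtain
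\begin{equation}\label{up}
\E\sum_jF(y_j)e^{bv_j}\leq C\int Fe^{-b\zeta_N}.
\end{equation}

Next, for $|k|\leq6R$, take $F=1$ and
\[
G_j=\frac{\int_{I_k}e^{-bh^{(j)}}}{1+\#\{i\neq j:\ y_i\in I_k\}}\geq\frac{\int_{I_k}e^{-bh}}{1+n_k}.
\]
Then $\sum_j\E[G_j/z_j]=\E\sum_{j:\,y_j\in I_k}1/n_k\leq1$. By Jensen's inequality and (\ref{energy}), $\sum_je^{bh^{(j)}(y_j)}\geq cNe^{b\bar h}$. So (\ref{resample}) yields
\begin{equation}\label{down}
\E\Big[\frac1{1+n_k}\int_{I_k}e^{-bv}\Big]\leq C,\qquad |k|\leq6R .
\end{equation}

Now set
\[
Y=\sum_j\Big(\frac1N+\frac1{\jp{y_j}^2}\Big)e^{bv_j}+\sum_{|k|\leq6R}\frac{\int_{I_k}e^{-bv}}{\jp k^2(1+n_k)},\qquad W=1+\log(1+Y).
\]
By (\ref{up}) and (\ref{down}), $\E e^W\leq C$. Put $q_k=\int_{I_k}\max(-v,0)$. The definition of $W$ and Jensen's inequality give
\begin{gather}
\sum_jv_j\leq CWN,\qquad v_j\leq CW+C\log\min(N,\jp{y_j}),\label{W1}\\
q_k\leq C\big(W+\log\jp k+\log(1+n_k)\big),\qquad |k|\leq6R.\label{W2}
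\end{gather}
The rest of the proof is deterministic.

\medskip
\textbf{(3)} {\it A crude bound on the whole line.} Let
\[
r=N^{1/(2-s)},\qquad \kappa=\frac{1-s}{2-s},\qquad \delta=1-s-\kappa>0 .
\]
The Cauchy--Schwarz inequality for the kernel $g_r$, together with (\ref{energy}) and (\ref{W1}), gives
\[
|g_r*(\omega-\mu)|\leq(r^{-s}\mathcal E_r)^{1/2}\leq CWN^\kappa .
\]
Also $0\leq(g-g_r)*\mu\leq Cr^{1-s}=CN^\kappa$. We have $h\geq g_r*(\omega-\mu)-(g-g_r)*\mu$ and
\[
N\bar h=\int g_r*(\omega-\mu)\,d\mu+\int(g-g_r)*\mu\,d(\omega-\mu).
\]
Therefore
\begin{equation}\label{crude}
|\bar h|\leq CWN^\kappa,\qquad v\geq-CWN^\kappa\ \text{ on }\R .
\end{equation}

\textbf{(4)} {\it Counting particles.} If $y_j\in I_k$, then by (\ref{gr}),
\[
v_j-v*p_1(y_j)=\sum_{i\neq j}(g-g_1)(y_j-y_i)-1-(g-g_1)*\mu(y_j)\geq cn_k-C .
\]
Since $p_1(z)\leq C\jp z^{s-2}$, it follows from (\ref{W1}) that, for every $k$,
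\begin{equation}\label{count}
n_k\leq CW+C\log\min(N,\jp k)+C\sum_l\jp{k-l}^{s-2}q_l .
\end{equation}
In particular, (\ref{crude}) gives $n_k\leq CWN^\kappa$ for all $k$.

Let $M=\max_{|k|\leq4R}n_k/\log\jp k$. For $|l|\leq6R$ we have
\[
\log(1+n_l)\leq\log(1+M)+C\log\jp l .
\]
For $|l|\leq4R$ this follows from the definition of $M$, and for $|l|>4R$ from $n_l\leq N$. Insert this and (\ref{W2}) into (\ref{count}) with $|k|\leq4R$. By (\ref{crude}), the terms with $|l|>6R$ contribute at most $CWN^\kappa R^{s-1}\leq CW$. We obtain $M\leq CW+C\log(1+M)$, and hence $M\leq CW$. Thus
\begin{equation}\label{nq}
n_k+q_k\leq CW\log\jp k,\qquad |k|\leq4R .
\end{equation}
This proves (\ref{L1}).

\medskip
\textbf{(5)} {\it The maximum principle.} Let $\chi\in C_c^\infty((-1,1))$ be an even probability density and put $u=v*\chi$. Then $u$ is smooth, tends to $-\bar h$ at infinity, and satisfies
\[
\Lambda u=\chi*\omega-\chi*\mu .
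\]
Suppose that $|z-y_j|\leq1$. For $|y-y_j|\geq3$ we have $|g*\chi(z-y)-g(y_j-y)|\leq C\jp{y-y_j}^{-1-s}$. For the remaining $y$ we use that $g*\chi$ is bounded and that $g$ is nonnegative and locally integrable. This gives
\begin{equation}\label{near}
u(z)\leq v_j+C+C\sum_i\jp{y_i-y_j}^{-1-s}.
\end{equation}

If $\sup u>-\bar h$, the supremum is attained at a point $z$, and $\Lambda u(z)>0$. Then $\chi*\omega(z)>0$, so some particle lies within distance $1$ of $z$. By (\ref{near}), (\ref{W1}), (\ref{crude}) and the bound $n_k\leq CWN^\kappa$, we conclude that in all cases
\begin{equation}\label{glob}
|u|\leq C_1WN^\kappa\ \text{ on }\R .
\end{equation}

To improve this near the origin, let $\gamma=\theta-s\in(0,1-s)$. Choose a smooth $\psi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put
\[
\Psi(z)=\eta\Big[(1+z^2)^{\gamma/2}+N^{1-s}\big(1-\psi(z/R)\big)\Big].
\]
Since $\gamma<1-s$ and $R=\varepsilon N$, we can fix $\eta>0$, independent of $N$, so that $|\Lambda\Psi|\leq1/2$. Consider the event $\mathcal G=\{C_1W\leq\eta N^\delta\}$. On $\mathcal G$, (\ref{glob}) gives $u<\Psi$ outside $[-2R,2R]$.

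If $u-\Psi$ has a positive maximum, it is therefore attained at some $|z|\leq2R$. At this point $\Lambda(u-\Psi)(z)>0$, so
\[
\chi*\omega(z)>\chi*\mu(z)+\Lambda\Psi(z)\geq0 .
\]
Again a particle $y_j$ lies within distance $1$ of $z$. In (\ref{near}), the particles in the cells $I_k$ with $|k|\leq4R$ are controlled by (\ref{nq}), and the others contribute at most $CNR^{-1-s}$. Hence $u(z)\leq CW\log\jp z$, and
\[
\max(u-\Psi)\leq\sup_z\big(CW\log\jp z-\eta|z|^\gamma\big)\leq CW^2 .
\]
The bound on $q_k$ in (\ref{nq}) controls $u$ from below. Altogether,
\begin{equation}\label{ubound}
|u(z)|\leq CW^2\jp z^\gamma\qquad\text{for } |z|\leq R,\ \text{ on }\mathcal G .
\end{equation}

\textbf{(6)} {\it The discrepancy.} Let $|x|\leq N^\delta$. Outside $\mathcal G$ we have $\jp x\leq CW$, so (\ref{L2}) follows from (\ref{nq}). On $\mathcal G$, put $\phi=1_{J_x}*\chi$. Since $g*\Lambda\phi=\phi$ and $\int\Lambda\phi=0$,
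\[
\int\phi\,d(\omega-\mu)=\int v\,\Lambda\phi=\int u\,\Lambda1_{J_x}.
\]
Direct integration shows that $|\Lambda1_{J_x}(z)|\leq C(|z|^{s-1}+|z-x|^{s-1})$, and that $|\Lambda1_{J_x}(z)|\leq C|x||z|^{s-2}$ for $|z|\geq2|x|$. By (\ref{ubound}) and (\ref{glob}),
\[
\Big|\int\phi\,d(\omega-\mu)\Big|\leq CW^2\jp x^{s+\gamma}+CWN^\kappa|x|R^{s-1}\leq CW^2\jp x^\theta .
\]
By (\ref{nq}), replacing $\phi$ by $1_{J_x}$ changes the integral by at most $CW\log\jp x$. This proves (\ref{L2}). \hfill$\square$

\section{The Gibbs limit as $N\to\infty$}

\begin{proposition}\label{limit}
The laws of $\omega_N$ are tight, and every limit point is a tempered Gibbs state at inverse temperature $b=\beta\rho^s$.
\end{proposition}
{\it Proof}. \textbf{(1)} {\it Tightness.} By (\ref{L1}), all moments of $\omega_N(J)$ are bounded in $N$ for each bounded interval $J$. This gives tightness. Let $P$ be the limit along a subsequence. From (\ref{L1}) and $\omega_N(\R)=N$ we get, for $L\geq2$,
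\begin{equation}\label{tail}
\E\sum_{|y_i|\geq L}|y_i|^{-1-s}\leq CL^{-s}\log L+CN^{-s}.
\end{equation}
By Fatou's lemma, $\sum_{y\in\omega}\jp y^{-1-s}<\infty$ holds $P$-almost surely.

\medskip
\textbf{(2)} {\it The DLR equations.} Choose a bounded open interval $J$ and a large $L$ such that $P$ has no fixed atom in $\partial J\cup\{\pm L\}$. This excludes only countably many points. Let $\Gamma$ be the Markov kernel that resamples the points in $J$ according to (\ref{DLR}). Let $\Gamma^L$ be the same kernel with the exterior sum restricted to $|y|<L$. Let $F$ be bounded and continuous. Then $\Gamma^LF$ is bounded, and it is continuous at every configuration with no point in $\partial J\cup\{\pm L\}$.

By (\ref{micro}), the conditional law of $\omega_N$ in $J$ differs from $\Gamma^L$ only by a one-body potential. Its oscillation on $J$ is at most
\[
t=C_J\Big(N^{1-s-a}+\sum_{|y_i|\geq L}|y_i|^{-1-s}\Big),
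\]
where the first term accounts for $V_N$. With $n=\omega_N(J)$, the ratio of the two conditional densities lies between $e^{-bnt}$ and $e^{bnt}$. Therefore
\[
|\E F(\omega_N)-\E\,\Gamma^LF(\omega_N)|\leq2\|F\|_\infty\,\E\min(1,bnt).
\]
By (\ref{tail}) and $a>1-s$, the right side tends to zero as $N\to\infty$ and then $L\to\infty$. The same density comparison shows that $\Gamma^LF\to\Gamma F$ holds $P$-almost surely. Thus $P\Gamma=P$.

Since $\Gamma$ preserves $\omega|_{J^c}$ and $\omega(J)$ and depends only on them, this is the DLR equation in $J$. Every bounded interval is contained in such a $J$, so the equations hold in all bounded open intervals by consistency.

\medskip
\textbf{(3)} {\it Temperedness.} Fix $\theta\in(s,(1+s)/2)$. Being a Gibbs state, $P$ has no fixed atoms. Hence the counts $\omega_N(J_x)$ converge jointly in law for $x$ in any finite set $S$. Also $\mu_N(J_x)\to|x|$, by continuity of $\rho_V$ at $x_*$. By (\ref{L2}) and Fatou's lemma, the moments in (\ref{temp}), with the supremum restricted to $S$, are bounded independently of $S$. Let $S$ increase to $\mathbb Z$. The monotonicity of $\omega(J_x)$ on each half-line extends the bound to all real $x$. \hfill$\square$

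\section{Gibbs states and optimal transport}

In this section $P$ is a tempered Gibbs state at inverse temperature $b$. Increasing $\theta$ if necessary, we assume that $s<\theta<(1+s)/2$.

\subsection{Short gaps and translation invariance}

\begin{lemma}\label{short}
There is a random variable $W\geq1$ with finite moments of all orders such that, almost surely,
\begin{align}
|\omega([x,y])-(y-x)|&\leq W(\jp x^\theta+\jp y^\theta)&&\text{for all } x<y,\label{a}\\
\sum_{y\in\omega:\,0<|y-x|\leq1}g(x-y)&\leq W\jp x^\theta&&\text{for all } x\in\omega.\label{b}
\end{align}
\end{lemma}
{\it Proof}. The first bound follows from (\ref{temp}). For $k\in\mathbb Z$ let $J=(k-1,k+2)$ and $J^+=(k-2,k+3)$, and put
\[
m_k=\omega(J^+)+\sum_{y\in\omega\setminus J^+}\jp{y-k}^{-1-s}.
\]
By (\ref{a}), $\omega([k-r,k+r])\leq CW\jp k^\theta r$ for $r\geq1$. Hence $m_k\leq CW\jp k^\theta$.

Choose a point $x$ of $\omega\cap J$ uniformly at random and condition on all the other points. Its density on $J$ is proportional to $e^{-b\phi-b\tilde\phi}$. Here $\phi$ is the sum of $g(\cdot-y)$ over the other points $y\in J^+$, and $\tilde\phi$ has oscillation at most $Cm_k$. Since $\int_J\phi\leq Cm_k$, Jensen's inequality shows that the conditional expectation of $e^{b\phi(x)}$ is at most $e^{C'm_k}$.

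Let $Y_k$ be the average of $e^{b\phi(x)-C'm_k}$ over $x\in\omega\cap J$, with $Y_k=0$ if there is no such point. Then $\E Y_k\leq1$, so $Y=\sum_k\jp k^{-2}Y_k$ is integrable. For each $x\in\omega\cap[k,k+1)$,
\[
\phi(x)\leq C\big(m_k+\log(1+Y)+\log\jp k\big).
\]
This gives (\ref{b}) after enlarging $W$. \hfill$\square$

\begin{lemma}\label{stat}
The process $P$ is stationary.
\end{lemma}
{\it Proof}. Let $\psi_L=\psi(\cdot/L)$, with $\psi$ as in Section 2. We work with the conditional density proportional to $e^{-bH_J}$ for $J=(-3L,3L)$. It vanishes to infinite order on the diagonals, and $\psi_L$ vanishes near $\partial J$. So integration by parts along $D=\sum_j\psi_L(x_j)\partial_j$ produces no boundary terms, and
\[
\E[DF]=\E[FA],\qquad A=b\,DH_J-\sum_j\psi_L'(x_j).
\]
Take $F=A$, and integrate by parts once more in the term $\sum_j(\psi_L\psi_L')(x_j)\partial_jH_J$ of $D^2H_J$. This gives
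\begin{equation}\label{A2}
\E A^2=\E\Big[b\sum_{\{x,y\}\subset\omega}g''(x-y)\big(\psi_L(x)-\psi_L(y)\big)^2+\sum_{x\in\omega}\psi_L'(x)^2\Big].
\end{equation}

By Lemma \ref{short}, there are at most $CWL$ points $x$ in $[-2L,2L]$. For each of them,
\[
\sum_{0<|y-x|\leq L}g(x-y)\leq CW(L^\theta+L^{1-s}),\qquad
\sum_{|y-x|>L}g''(x-y)\leq CWL^{-1-s}.
\]
Use $g''(x-y)(\psi_L(x)-\psi_L(y))^2\leq CL^{-2}g(x-y)$ for the pairs with $|x-y|\leq L$. Then (\ref{A2}) yields $\E A^2\leq C(L^{\theta-1}+L^{-s})$, which tends to zero as $L\to\infty$.

Let $\phi\in C_c^\infty$ be nonnegative and put $F_t=\exp(-\sum_{x\in\omega}\phi(x+t))$. For fixed $t$ and large $L$ we have $\partial_tF_t=DF_t$. Hence $|\partial_t\E F_t|\leq(\E A^2)^{1/2}\to0$. So the Laplace functional of $P$ is translation invariant. \hfill$\square$

\subsection{The law of a block of particles}

By (\ref{temp}), $P$ has intensity one. Its Palm measure $P_0$ is defined by
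\[
\E_0G=\E\sum_{x\in\omega\cap[0,1)}G(\omega-x).
\]
Under $P_0$, label the points in increasing order with $x_0=0$. The gaps $\xi_j=x_j-x_{j-1}$ form a stationary sequence, and its law determines $P$ \cite[Chapter 13]{DVJ}. We write $\|\cdot\|_p$ for the norm of $L^p(P_0)$.

A translation by $x\in[0,1)$ changes the best constant $W$ in Lemma \ref{short} by a bounded factor. By the Cauchy--Schwarz inequality, that lemma therefore also holds under $P_0$. Applying (\ref{a}) to $[0,x_k]$ gives $|x_k-k|\leq CW^{1/(1-\theta)}k^\theta$ for $k\geq1$, and (\ref{b}) gives $\xi_1^{-s}\leq CW$. Also $k/x_k\leq k^{-1}\sum_{j=1}^k\xi_j^{-1}$ by convexity. Thus, for all $p<\infty$ and $k\geq1$,
\begin{equation}\label{mom}
\|x_k-k\|_p\leq C_pk^\theta,\qquad \|k/x_k\|_p\leq C_p .
\end{equation}
Since $|g'(x_k)-g'(k)|\leq C|x_k-k|\min(x_k,k)^{-s-2}$, H\"older's inequality and stationarity give
\begin{equation}\label{force}
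\|g'(x_j-x_i)-g'(j-i)\|_2\leq C|j-i|^{\theta-s-2},\qquad i\neq j .
\end{equation}
In particular, the series
\[
f_j=\sum_{i\neq j}g'(x_j-x_i)
\]
converges absolutely in $L^2(P_0)$.

Fix $K\geq1$. Let $X$ be the orthogonal projection of $(x_0,\dots,x_K)$ onto the hyperplane $\mathcal V=\{z\in\R^{K+1}:\sum_jz_j=0\}$, and let $f=(f_0,\dots,f_K)$.

\begin{lemma}\label{score}
The law of $X$ has a density $\nu\in W^{1,1}(\mathcal V)$, and $\nabla\nu=\sigma\nu$ with
\[
\sigma(X)=-b\,\E_0[f\,|\,X]\in L^2(P_0).
\]
\end{lemma}
{\it Proof}. Under $P$, let $y_1<y_2<\cdots$ be the points in $(0,\infty)$, and let $l\geq2$. Apply the DLR equation in $(0,L)$ on the event $\{y_{l+1}<L\}$, and let $L\to\infty$. This shows that, given all the other points, $y_l$ has a smooth density on $(y_{l-1},y_{l+1})$. The density vanishes at both endpoints, and its logarithmic derivative at $y$ is $-b\sum_{z\in\omega,\,z\neq y_l}g'(y-z)$.

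Since the gap sequence is stationary under $P_0$,
\[
\E_0G=\sum_{m\geq1}\E\big[1_{\{y_m<1\}}\,G(\omega-y_{m+1})\big].
\]
Let $F\in C_c^\infty(\mathcal V)$, regarded as a translation invariant function of $(x_0,\dots,x_K)$, and let $0\leq j\leq K$. In the $m$-th term, $x_j$ corresponds to $y_{m+1+j}$, on which the indicator does not depend. Integrating by parts in this variable and summing over $m$ gives
\[
\E_0[\partial_jF(X)]=b\,\E_0[F(X)f_j].
\]
So $\E_0[f|X]$ takes values in $\mathcal V$, and the distributional gradient of the law of $X$ is $\sigma$ times that law. A finite measure whose gradient is a finite measure has a density of bounded variation. The gradient is then absolutely continuous as well, which proves the lemma. \hfill$\square$

\subsection{Uniqueness}

\begin{proposition}\label{atmost}
There is at most one tempered Gibbs state at inverse temperature $b$.
\end{proposition}
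{\it Proof}. Let $P$ and $P'$ be two such states, with a common exponent $\theta\in(s,(1+s)/2)$. Primes refer to $P'$. Couple $X$ and $X'$ optimally for the quadratic cost. Given $(X,X')$, sample the two full configurations independently from the conditional laws $P_0(\cdot\,|X)$ and $P_0'(\cdot\,|X')$. Theorem \ref{mono} and Lemma \ref{score} give
\begin{equation}\label{key}
\E\sum_{j=0}^K(f_j-f_j')(X_j-X_j')\leq0 .
\end{equation}

Write $f_j=f_j^{\rm in}+f_j^{\rm out}$, according to whether the index $i$ in the sum belongs to $\{0,\dots,K\}$ or not. Since $g'$ is odd,
\[
\sum_{j=0}^K(f_j^{\rm in}-f_j'^{\,\rm in})(X_j-X_j')=\sum_{0\leq i<j\leq K}\Theta(x_j-x_i,\,x_j'-x_i'),
\]
where $\Theta(r,r')=(g'(r)-g'(r'))(r-r')$. Both configurations are ordered, so all arguments of $\Theta$ are positive. The convexity of $g$ on $(0,\infty)$ gives
\begin{equation}\label{conv}
\Theta(r,r')\geq s(s+1)\frac{(r-r')^2}{\max(r,r')^{s+2}}\geq0 .
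\end{equation}
We keep only the terms with $j=i+1$.

For the exterior forces, compare both $f_j^{\rm out}$ and $f_j'^{\,\rm out}$ with the same lattice sum $\sum_{i\notin[0,K]}g'(j-i)$. By (\ref{force}), in the $L^2$ norm of the coupling,
\[
\|f_j^{\rm out}-f_j'^{\,\rm out}\|_2\leq C(j+1)^{\theta-s-1}+C(K+1-j)^{\theta-s-1}.
\]
The sum of these bounds over $j$ is at most $CK^{\theta-s}$. By (\ref{mom}), both $X_j$ and $X_j'$ are within $CK^\theta$ of $j-K/2$ in $L^2$. So (\ref{key}) implies
\[
\sum_{j=1}^K\E\,\Theta(\xi_j,\xi_j')\leq CK^{2\theta-s}.
\]
The gaps have finite moments of all orders. By (\ref{conv}) and the Cauchy--Schwarz inequality,
\[
\frac1K\sum_{j=1}^K\E|\xi_j-\xi_j'|\leq CK^{\theta-(1+s)/2}.
\]

Let $F$ be a bounded Lipschitz function of $m$ consecutive gaps. Its expectation under $P_0$, and under $P_0'$, is the same at each of the $K-m+1$ positions in the block. Averaging over these positions, we get $|\E_0F-\E_0'F|\leq C_FK^{\theta-(1+s)/2}$ for $K\geq2m$. Letting $K\to\infty$ shows that $P_0=P_0'$, and hence $P=P'$. \hfill$\square$

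\section{Proof of Theorems \ref{uniq} and \ref{main}}

{\it Proof of Theorem \ref{uniq}}. For $V(x)=x^2/2$, the equilibrium density is a multiple of $(r_0^2-x^2)_+^{(1+s)/2}$ for some $r_0>0$; see \cite[Section 2]{CHSV}. So $0$ is a bulk point. Proposition \ref{limit}, with $\beta=b\rho_V(0)^{-s}$, provides a tempered Gibbs state $P$ at inverse temperature $b$. It is unique by Proposition \ref{atmost} and stationary by Lemma \ref{stat}.

If $B$ is a tail event with $P(B)>0$, then $P(\cdot\,|B)$ again satisfies (\ref{DLR}) and (\ref{temp}). It therefore equals $P$, which forces $P(B)=1$. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{main}}. By Proposition \ref{limit} and Theorem \ref{uniq}, the laws of $\omega_N$ are tight and their only limit point is $\Riesz_{s,b}$. This proves (i).

The sum in (ii) is a continuous function of the configuration. It is bounded by $\|f\|_\infty\,\omega_N(J)^k$ for a bounded interval $J$. By (\ref{L1}) it is uniformly integrable, so (ii) follows from (i).

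For (iii), let $\omega_N^1,\dots,\omega_N^m$ be the processes at $m$ distinct bulk points, and argue by induction on $m$. Take nonnegative $\phi_2,\dots,\phi_m\in C_c(\R)$ and put
\[
G_N=\exp\Big(-\sum_{i=2}^m\int\phi_i\,d\omega_N^i\Big).
\]
By the induction hypothesis, $\E G_N$ has a positive limit. So the probability measure $G_NP_N/\E G_N$ has a uniformly bounded density with respect to $P_N$, and Theorem \ref{local} holds for $\omega_N^1$ under this measure.

For a fixed bounded $J$ and large $N$, the weight $G_N$ does not depend on the positions of the points of $\omega_N^1$ in $J$. Their conditional law is therefore unchanged. The proof of Proposition \ref{limit} used only this conditional law and Theorem \ref{local}. Hence $\omega_N^1$ has the same limit under $G_NP_N/\E G_N$ as under $P_N$. The joint Laplace functional thus factorizes in the limit, which proves (iii). \hfill$\square$

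\section{Double-well potentials and some conjectures}

Theorem \ref{main} covers $V(x)=|x|^p$ for every $p>1-s$, including potentials with a cusp at the origin. It also covers the double-well potentials
\[
V(x)=\frac{x^4}4+\frac{cx^2}2,\qquad c\in\R .
\]
For $c<0$, the convexity criterion of \cite{LLX} for convergence of the macroscopic flow does not apply. Our argument is unaffected, because $V_N$ has vanishing oscillation on bounded intervals. Only the convexity of the repulsion remains in the limit. In particular, when the support of $\mu_V$ splits into several cuts, the local statistics at bulk points in different cuts are asymptotically independent Riesz processes.

Two questions are left open. The proof of Proposition \ref{atmost} needs $\theta<(1+s)/2$. However, the force linearized about the lattice is an operator of order $1+s$, whose harmonic functions of sublinear growth are constant. This suggests that a density condition alone should suffice.

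\begin{conjecture}
Let $0<s<1$ and $b>0$. If a Gibbs state at inverse temperature $b$ satisfies $\omega(J_x)/|x|\to1$ almost surely as $|x|\to\infty$, then it is $\Riesz_{s,b}$.
\end{conjecture}

We passed to the limit by compactness, although the local law and the block comparison both give power bounds.

\begin{conjecture}
If $V$ satisfies (\ref{V}) and $f$ is smooth with compact support, then the error in Theorem \ref{main} (ii) is $O(N^{-\alpha})$ for some $\alpha>0$.
\end{conjecture}

\end{document}
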